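\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\ga}{\alpha}
\newcommand{\gga}{\gamma}
\newcommand{\gl}{\lambda}
\newcommand{\gk}{\kappa}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\CK}{\mathcal C_K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tf}{\textsc{f}}

\begin{document}

\title[Cluster merging and critical slope]{Cluster merging, fractional moments and the critical slope of random copolymers}
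\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the random copolymer with excursion exponent $\ga$, Bolthausen, den Hollander and Opoku conjectured that the weak-disorder slope of the critical curve is $\frac{2+\ga}{2(1+\ga)}$ for every $\ga>0$. This was known for $\ga>1$. We prove the formula for $\ga=1$ and show that it fails near both ends of $(0,1)$. The slope is $\frac1{1+\ga}+(2+o(1))\ga^2$ as $\ga\searrow0$, and $\frac34+\frac{1+o(1)}{4\sqrt\pi}(2(1-\ga))^{1/4}$ as $\ga\nearrow1$. For every $\ga\ge1$ we also find the second term of the critical curve. The proof rests on a localization criterion and a delocalization criterion which have the same threshold.
\end{abstract}

\maketitle

\section{Introduction}

The copolymer at a selective interface \cite{GHLO} describes a chain of randomly charged monomers lying between two solvents. In its standard version the chain is a simple random walk $S$, and the partition function is
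\begin{equation}\label{eq:srw}
Z_{N,\go}=\bE^{\rm SRW}\Big[e^{-2\gl\sum_{n=1}^N(\go_n+h)\ind_{\{S_{n-1}+S_n<0\}}}\ind_{\{S_N=0\}}\Big].
\end{equation}
Here the $\go_n$ are IID standard Gaussian variables, $\gl>0$ is the coupling strength, and $h\ge0$ is a bias in favor of the upper solvent. The chain stays at the interface for $h<h_c(\gl)$ and leaves it for $h>h_c(\gl)$. The limit of $h_c(\gl)/\gl$ as $\gl\searrow0$ is called the critical slope. When $S$ is replaced by a process whose excursions have tail exponent $\ga$, the slope depends on $\ga$ alone.

Toninelli \cite{T} proved that the slope is at most some $\rho(\ga)<1$. The best possible $\rho(\ga)$ was later conjectured to be $(2+\ga)/(2(1+\ga))$ \cite{BdHO}, and this was proved for $\ga>1$ in \cite{BCPSZ}. We show that the conjecture holds at $\ga=1$ but is false in general: the slope is smaller than predicted for small $\ga$, and larger than predicted for $\ga$ slightly below $1$. In both cases we obtain sharp asymptotics, including the constants.

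As in \cite{T,DGLT}, we combine coarse graining with fractional moments. The difference is that we take the moment of order exactly $1/(1+\ga)$, for which the usual coarse-grained sums diverge logarithmically. We organize these sums by letting favorable stretches of disorder merge, scale after scale. This leads to the recursion that Derrida and Retaux \cite{DR} proposed as a toy model for depinning.

\section{The general copolymer model}

Let $\tau=\{\tau_0=0,\tau_1,\dots\}$ be a recurrent renewal process on the integers, of law $\bP$, with
\begin{equation}\label{eq:K}
K(n):=\bP(\tau_1=n)\stackrel{n\to\infty}\sim \CK\,n^{-1-\ga},\qquad \ga,\CK>0 .
\end{equation}
For IID standard Gaussian charges $\go$, of law $\bbP$, set
\[
Z_{N,\go}:=\bE\Bigg[\prod_{j\ge1:\,\tau_j\le N}\frac{1+e^{-2\gl\sum_{\tau_{j-1}<i\le\tau_j}(\go_i+h)}}2\,\ind_{\{N\in\tau\}}\Bigg].
\]
Up to periodicity, \eqref{eq:srw} is of this form with $\ga=1/2$. The free energy $\tf(\gl,h):=\lim_N N^{-1}\bbE\log Z_{N,\go}$ is non-increasing in $h$. It is non-negative because $Z_{N,\go}\ge K(N)/2$. We write
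\[
h_c(\gl):=\sup\{h:\tf(\gl,h)>0\},\qquad \gga:=\frac1{1+\ga},\qquad u(n):=\bP(n\in\tau).
\]

\subsection{Earlier results on the critical slope}

The rare-stretch strategy of \cite{M,BG} and the annealed bound give $\gga\le h_c(\gl)/\gl\le1$. The following universality theorem was proved in \cite{BdH} for the simple random walk and in \cite[Th.~1.5]{CG} in general: if $0<\ga<1$, then
\begin{equation}\label{eq:univ}
m_\ga:=\lim_{\gl\searrow0}\frac{h_c(\gl)}\gl\quad\text{exists and depends on $K(\cdot)$ only through $\ga$.}
\end{equation}
The strict bound $\limsup h_c(\gl)/\gl<1$ is due to \cite{BGLT} for $\ga>1$ and to \cite{T} for every $\ga>0$. As far as we know, it has remained the best upper bound for $\ga\le1$.

In \cite{BdHO} it is shown that $\liminf h_c(\gl)/\gl$ exceeds $\gga$ for all $\ga>0$, and is at least $(1+\gga)/2$ for $\ga\ge1$. The same paper (Section 1.5, where $\ga$ denotes our $1+\ga$) conjectures that
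\begin{equation}\label{eq:conj}
\lim_{\gl\searrow0}\frac{h_c(\gl)}\gl=\frac{1+\gga}2=\frac{2+\ga}{2(1+\ga)}\qquad\text{for all }\ga>0 .
\end{equation}
At $\ga=1/2$ this gives $5/6$, in agreement with the simulations of \cite{CGG}. For $\ga>1$, \eqref{eq:conj} was proved in \cite{BCPSZ}.

\subsection{Sharp asymptotics for the critical slope}

Our main result disproves \eqref{eq:conj}.

\begin{theorem}\label{th:main}
One has
\begin{align}
m_\ga&=\frac1{1+\ga}+(2+o(1))\,\ga^2&&\text{as }\ga\searrow0,\label{eq:zero}\\
m_\ga&=\frac{2+\ga}{2(1+\ga)}+(1+o(1))\,\frac{(2(1-\ga))^{1/4}}{4\sqrt\pi}&&\text{as }\ga\nearrow1.\label{eq:one}
\end{align}
In particular, there is $\ga_0>0$ such that $m_\ga<\frac{2+\ga}{2(1+\ga)}$ for $0<\ga<\ga_0$, and $m_\ga>\frac{2+\ga}{2(1+\ga)}$ for $1-\ga_0<\ga<1$.
\end{theorem}

The same proof establishes \eqref{eq:conj} at $\ga=1$, and sharpens the result of \cite{BCPSZ} for Gaussian charges.

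\begin{theorem}\label{th:second}
Let $K(\cdot)$ satisfy \eqref{eq:K} with $\ga\ge1$. As $\gl\searrow0$,
\[
\frac{h_c(\gl)}\gl-\frac{2+\ga}{2(1+\ga)}\sim
\begin{cases}
\dfrac1{4\sqrt\pi}\,\big(\log(1/\gl)\big)^{-1/4}&\text{if }\ga=1,\\[3mm]
\dfrac{\gga}{2\Gamma(\gga)}\Big(\dfrac{2\CK}{\bE\tau_1}\Big)^{\gga/2}\gl^{(\ga-1)/(\ga+1)}&\text{if }\ga>1.
\end{cases}
\]
\end{theorem}

In all these limits the polymer gains energy from rare clusters, which it joins by long upper excursions. The proof has two steps.
\begin{enumerate}
\item We show that, for dilute clusters of weight $W$, the transition occurs when the mean of $W^\gga\log_+W^\gga$ per coarse-grained site crosses $1/2$.
\item We compute this mean through exponential functionals of Brownian motion.
\end{enumerate}
The threshold in (1) is a continuous form of the critical manifold that Collet, Eckmann, Glaser and Martin \cite{CEGM} found for the recursion of \cite{DR}. That such a flow should govern depinning was argued on physical grounds in \cite{TC,DR}. Our contribution in step (1) is to bound the polymer on the line by this recursion from both sides.

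\begin{rem}\rm
By \cite[Th.~1.5]{CG}, Theorem \ref{th:main} also applies to any centered charges of unit variance with locally finite exponential moments, and when $\CK$ is replaced by a slowly varying function. It gives no new bound for $\ga$ in the middle of $(0,1)$. In particular, we do not decide whether $m_{1/2}=5/6$.
\end{rem}

\section{Proof of Theorems \ref{th:main} and \ref{th:second}}

Put $h=m\gl$ and $\eta:=2\gl^2$, and place the $n$-th monomer at $\eta n$. Then $V_{\eta n}:=-2\gl\sum_{i=1}^n(\go_i+h)$ is the restriction of a two-sided Brownian motion $V$ with variance $2$ and drift $-m$.

A path is a sequence of consecutive excursions with endpoints in $\eta\Z$, each of which is upper or lower. An excursion $(s,t)$ has weight $\frac12K((t-s)/\eta)$, multiplied by $e^{V_t-V_s}$ if it is lower. Let $Z(s,t)$ be the total weight of the paths from $s$ to $t$, so that $Z(s,s)=1$ and $Z(0,\eta N)=Z_{N,\go}$. Sums over positions always run over $\eta\Z$.

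Given $T\in\eta\N$, define the blocks $B_i:=((i-1)T,iT]$. A random variable \emph{lives on} an interval $I\subset\Z$ if it is a function of the increments of $V$ in the blocks $B_i$, $i\in I$.

\subsection{Two criteria}

The first criterion involves the following data.
\begin{itemize}
\item A countable, translation-invariant family of \emph{clusters}. A cluster $c$ has a support, which is an interval of $|c|$ integers, and a weight $W(c)\ge0$ living on it. Translating $c$ does not change the law of $W(c)$.
\item For every finite non-empty interval $J\subset\Z$, a variable $G_0(J)\ge0$ living on $J$, with $\bbE G_0(J)\le|J|^{-1-\ga}$.
\end{itemize}
A \emph{chain} is a non-empty finite sequence of clusters, ordered from left to right, whose supports are separated by non-empty intervals called gaps. Its weight is the product of the $W$ of its clusters and the $G_0$ of its gaps. Let $S_N$ be the total weight of the chains contained in $\{1,\dots,N\}$. Summing over the clusters whose support starts at $1$, define
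\begin{align*}
a&:=\sum_c\bbE\big[W(c)^\gga\log_+W(c)^\gga\big],\\
b&:=\Big(1+\frac1\ga\Big)\sum_c\bbE\big[W(c)^\gga\big]\log(|c|+2).
\end{align*}

\begin{lemma}\label{lem:deloc}
Let $0<\delta<1/2$. If $a\le\frac12-\delta$ and $b\le\delta^{3/2}/12$, then $\bbE S_N^\gga\le N$ for every $N$.
\end{lemma}

By Jensen's inequality the conclusion gives $\bbE\log S_N\le\gga^{-1}\log N$. Hence $\tf=0$ whenever the partition function is dominated by such a sum over chains.

For the second criterion, let $c_->0$ satisfy $\frac12K(t/\eta)\ge c_-t^{-1-\ga}$ for all $t\ge T$ in $\eta\N$, and set
\[
W_T:=c_-T^{-1-\ga}\sum_{0<s\le t\le T}Z(s,t).
\]
A \emph{minorant at scale $T$} is a variable $\xi$ living on the first block such that $0\le\xi\le W_T^\gga$.

\begin{lemma}\label{lem:loc}
For every $\delta>0$ there is $\gep>0$, depending only on $\delta$, with the following property. If some minorant satisfies $\bbE[\xi\log_+\xi]>\frac12+\delta$ and $\bbE\xi\le\gep$, then $\tf(\gl,h)>0$.
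\end{lemma}

Both lemmas are proved in Section \ref{sec:criteria}.

\subsection{Two dilute regimes}

By \eqref{eq:univ}, for $\ga<1$ we are free to choose $K(\cdot)$. We take $\sum_nK(n)z^n=1-(1-z)^\ga$. Then $\CK=\ga/\Gamma(1-\ga)$, the sequence $u$ is decreasing, and
\begin{equation}\label{eq:sibuya}
u(n)=\frac{\Gamma(n+\ga)}{\Gamma(\ga)\,n!}\sim\frac{n^{\ga-1}}{\Gamma(\ga)},\qquad \sum_{l=0}^nu(l)=\Big(1+\frac n\ga\Big)u(n).
\end{equation}

From now on, limits refer to a sequence of models with $\gl\to0$, in one of the two regimes below. When $\ga$ varies, we take $1/\eta$ to be an integer and $\gl$ as small as needed in terms of $\ga$. Thus any asymptotic relation valid for $\gl\to0$ at fixed $\ga$ can be used along the sequence. We also require $|h_c(\gl)/\gl-m_\ga|\le\ga^3(1-\ga)$.

\smallskip
\emph{Regime I:} $\ga\searrow0$. We set
\[
U:=V,\qquad D:=1,\qquad \gk:=m-\gga,\qquad g(L):=\ga^2L^{-1-\ga}.
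\]

\emph{Regime II:} either $\ga\nearrow1$, or $\ga\ge1$ and $K(\cdot)$ is fixed. With $u_*:=u(\lceil1/\eta\rceil)$, we set
\[
U_t:=\frac{V_t}2+\frac t4,\quad D:=\frac14,\quad \gk:=2m-1-\gga,\quad g(L):=r:=\frac12\CK\eta^{\ga-1}u_* .
\]
Recall that $u(n)\to1/\bE\tau_1$ for $\ga>1$, and $u(n)\sim1/(\CK\log n)$ for $\ga=1$ \cite[Th.~A.6]{G}. Hence, in the cases $\ga\nearrow1$, $\ga=1$ and $\ga>1$ respectively,
\begin{equation}\label{eq:r}
r\sim\frac{1-\ga}2,\qquad r\sim\frac1{4\log(1/\gl)},\qquad r\sim\frac{\CK(2\gl^2)^{\ga-1}}{2\,\bE\tau_1}.
\end{equation}

In both regimes $U$ has variance $2D$ and drift $-D(\gga+\gk)$, and $\gga$ tends to some $\gga_0\in(0,1]$. Define, for $\gk>0$,
\begin{equation}\label{eq:Phi}
\Theta:=\frac{D^{1-\gga}\gga}{\Gamma(\gga)},\qquad
\Phi:=D\gga^2\Theta^2\int_0^\infty L\,g(L)^\gga e^{-D\gga\gk L}\dd L .
\end{equation}

\begin{proposition}\label{prop:main}
In either regime, choose $m$ so that $\gk>0$ and $\Phi$ is constant along the sequence. If $\Phi>1/2$, then eventually $\tf(\gl,m\gl)>0$. If $\Phi<1/2$, then eventually $\tf(\gl,m\gl)=0$.
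\end{proposition}

We prove this in Section \ref{sec:prop} by checking the hypotheses of the two lemmas. The theorems follow from it and from the monotonicity of $\tf$ in $h$. In Regime I, \eqref{eq:Phi} gives $\gk\sim\ga^2/\Phi$, and letting $\Phi\to1/2$ from both sides yields \eqref{eq:zero}. In Regime II it gives $\gk^2=4\Theta^2r^\gga/\Phi$, so that
\[
\frac{h_c(\gl)}\gl-\frac{1+\gga}2\sim\sqrt2\,\Theta\,r^{\gga/2}=\frac{4^\gga\gga}{2\sqrt2\,\Gamma(\gga)}\,r^{\gga/2}.
\]
Inserting \eqref{eq:r}, we obtain \eqref{eq:one} and Theorem \ref{th:second}. \qed

\section{Proof of Lemmas \ref{lem:deloc} and \ref{lem:loc}}\label{sec:criteria}

\subsection{Proof of Lemma \ref{lem:deloc}}

We will apply the inequality $(\sum x_i)^\gga\le\sum x_i^\gga$ only to those chains in which no part is clearly worth skipping. The other parts will be averaged into the gaps.

Set $p:=1+1/\ga$, $z:=1+\delta$ and
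\[
x(c):=\log_+W(c)^\gga+p\log(|c|+2).
\]
For a chain $P=(c_1,\dots,c_j)$ with gap lengths $d_1,\dots,d_{j-1}$, let
\[
\#P:=j,\qquad X(P):=\prod W(c_i)\prod d_i^{-1-\ga},\qquad y(P):=\sum x(c_i)-\sum\log d_i .
\]
Let $P$ be a proper subchain of a chain $\pi$, made of consecutive clusters. One or two gaps of $\pi$ are adjacent to $P$, and we call $v(P)$ the smallest of their lengths. We say that $P$ is a \emph{run} if none of its own gaps is longer than $v(P)$. A run is \emph{weak} if $y(P)<\log v(P)$. A chain is \emph{stable} if it has no weak run.

\smallskip
\emph{Step 1: counting stable chains.} We claim that, summing over the chains which start at $1$,
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_Pz^{\#P}\,\bbE\big[X(P)^\gga;\,P\text{ stable}\big]\le\frac\delta{2pz}.
\end{equation}
Define a measure on $[0,\infty)$ by $\mu:=z\sum_c\bbE[W(c)^\gga;\,x(c)+1\in\cdot\,]$. Its mass is at most $zb/p$, and
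\begin{equation}\label{eq:mu}
2\int x\,\mu(\mathrm dx)\le2z(a+2b)\le1-\delta/2 .
\end{equation}
Let $H_d:=\sum_{i=1}^d1/i\le1+\log d$. We write each factor $1/d_i$ of $X(P)^\gga$ as the Lebesgue measure of the set of $\ell_i\in(H_{d_i-1},H_{d_i}]$. The clusters of a chain have independent weights. So $\Sigma$ is the mass which
\[
\mathcal M:=\sum_{j\ge1}\mu^{\otimes j}\otimes\mathrm{Leb}^{\otimes(j-1)}
\]
gives to the sequences $(x_1,\ell_1,\dots,\ell_{j-1},x_j)$ that come from stable chains.

For any such sequence let $Y:=\sum x_i-\sum\ell_i$ and $\ell^*:=\max\ell_i$, with $\ell^*=0$ if $j=1$. Ties among the $\ell_i$ have measure zero. Call the sequence \emph{admissible} if $j=1$, or if the two parts on either side of its largest gap are admissible and their values satisfy $Y_1,Y_2\ge\ell^*$. Admissible sequences have $Y\ge\ell^*$.

Stable chains give admissible sequences. Indeed, each part produced by the successive splittings is a run $P$, and $v(P)$ is the length $d_i$ of the gap at which it was split off. The value of this part is at least $y(P)+1\ge\log d_i+1\ge\ell_i$.

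Restrict $\mathcal M$ to the admissible sequences with $j\le n$ and all $x_i\le n$. This makes it finite, and our bound will not depend on $n$. Define
\begin{gather*}
F(\ell):=\mathcal M(\ell^*\le\ell),\qquad \beta(\ell):=\mathcal M(\ell^*\le\ell\le Y),\\
A(\ell):=\int_{\{\ell^*\le\ell\}}(Y-\ell)_+\dd\mathcal M .
\end{gather*}
An admissible sequence with largest gap $\ell$ is made of two sequences counted by $\beta(\ell)$, and $Y-\ell=(Y_1-\ell)+(Y_2-\ell)$. Also, $(Y-\ell)_+$ decreases at unit rate in $\ell$ until it vanishes. Therefore $F$ and $A$ are absolutely continuous, and almost everywhere
\[
F'\le\beta^2\le\beta F,\qquad A'\le2A\beta-\beta .
\]
The second inequality reads $(1-2A)'\ge2\beta(1-2A)$, whence
\[
1\ge1-2A(\ell)\ge(1-2A(0))\,e^{2\int_0^\ell\beta}.
\]
Thus $F(\infty)\le F(0)(1-2A(0))^{-1/2}$. By \eqref{eq:mu}, $\Sigma\le(zb/p)\sqrt{2/\delta}$. This implies \eqref{eq:Sigma}, since $z\le3/2$ and $b\le\delta^{3/2}/12$.

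\smallskip
\emph{Step 2: dressing the gaps.} Let $P$ be a chain inside an interval $J$, leaving non-empty intervals of lengths $v\le v'$ at the two ends of $J$, in either order. We say that $P$ is \emph{removable from $J$} if it is stable, none of its gaps is longer than $v$, and $y(P)<\log v$. Define, by induction on $|J|$,
\begin{equation}\label{eq:G}
G(J):=G_0(J)+\sum_{P\text{ removable from }J}\ \prod_{c\in P}W(c)\prod_{J'}G(J'),
\end{equation}
where $J'$ runs over the $\#P+1$ intervals of $J$ left free by $P$. The variable $G(J)$ lives on $J$. We prove by induction that
\begin{equation}\label{eq:EG}
\bbE G(J)\le z\,|J|^{-1-\ga}.
\end{equation}

Put $\Pi:=\prod_{c\in P}(|c|+2)$. If $P$ is removable, then
\[
|J|\le v'\Big(1+\sum_{c\in P}(|c|+1)\Big)\le v'\,\Pi,\qquad v>e^{y(P)}\ge X(P)^\gga\,\Pi^p .
\]
Removability depends on the disorder only through the weights of the clusters of $P$, which are independent of the $G(J')$. At most two translates of $P$ in $J$ have a given $v$. So the induction hypothesis gives
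\[
|J|^{1+\ga}\,\bbE G(J)\le1+2z\sum_Pz^{\#P}\,\bbE\Big[X(P)\,\Pi^{1+\ga}\!\!\sum_{v>X(P)^\gga\Pi^p}\!\!v^{-1-\ga};\ P\text{ stable}\Big],
\]
where now $P$ starts at $1$. For every $w>0$ we have $\sum_{v>w}v^{-1-\ga}\le p\,w^{-\ga}$. Since $p\ga=1+\ga$ and $1-\ga\gga=\gga$, the right-hand side is at most $1+2pz\Sigma\le z$. This proves \eqref{eq:EG}.

\smallskip
\emph{Step 3: resummation.} Fix $N$. We may assume that $G_0(J)=|J|^{-1-\ga}$ whenever $J\not\subset\{1,\dots,N\}$, because this does not affect $S_N$. For a chain $\pi$ in $\{1,\dots,N\}$, let $\mathcal J(\pi)$ be the set of intervals it leaves free in $\{1-N,\dots,2N\}$. The two outer ones have lengths between $N$ and $2N$. We claim that
\begin{equation}\label{eq:resum}
\sum_\pi\prod_{c\in\pi}W(c)\prod_{J\in\mathcal J(\pi)}G_0(J)\le\sum_{\pi\text{ stable}}\prod_{c\in\pi}W(c)\prod_{J\in\mathcal J(\pi)}G(J).
\end{equation}

Expand the right-hand side completely by means of \eqref{eq:G}. We show by induction on $\#\pi$ that the term of every $\pi$ occurs in the expansion. This is clear if $\pi$ is stable. Otherwise, take a weak run $P$ of $\pi$ which is minimal for inclusion. Every run of $P$ is a run of $\pi$ with the same $v$, so $P$ is stable. Hence $P$ is removable from the interval $J\in\mathcal J(\pi\setminus P)$ which contains it.

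The term of $\pi\setminus P$ occurs by induction, and its factor $G_0(J)$ arises as the first term of $G(J)$. Choose instead the term of $G(J)$ indexed by $P$, and then the first term of each $G(J')$. This produces the term of $\pi$, and \eqref{eq:resum} follows.

The left-hand side of \eqref{eq:resum} is at least $(2N)^{-2-2\ga}S_N$. Raise \eqref{eq:resum} to the power $\gga$ and use subadditivity, independence, and $\bbE G(J)^\gga\le z/|J|$. We get
\[
\bbE S_N^\gga\le(2N)^2\cdot N\cdot N^{-2}z\Sigma\le N .
\]
\qed

\subsection{Proof of Lemma \ref{lem:loc}}

Let $\xi$ be a minorant at scale $T$, and let $\xi^{(i)}$ be its translate to $B_i$. These variables are IID. Take $1\le i_1<\dots<i_j\le R$ with $i_{l+1}-i_l\ge2$. Consider the paths which visit exactly these blocks and go from each to the next by one upper excursion. They give, with the same constant $c_-$,
\begin{equation}\label{eq:glue}
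W_{RT}^\gga\ge\frac1R\prod_{l=1}^j\xi^{(i_l)}\prod_{l=1}^{j-1}\frac1{i_{l+1}-i_l+1}.
\end{equation}
We use \eqref{eq:glue} to build better minorants at larger scales. By truncation, we may assume that the given minorant $\xi_0$ is bounded.

\smallskip
\emph{Step 1: there is a bounded minorant with $\bbE[\xi\log_+\xi]\ge3$ and $\bbE\xi\le1/2$.} Choose an integer $R$ such that $\Delta:=\log R$ satisfies $2\Delta\delta/(1+\delta)\ge7$. Given a minorant $\xi_k$ at scale $R^kT$, call $i\in\{1,\dots,R\}$ \emph{large} if $\xi_k^{(i)}\ge R$. Set
\[
\xi_{k+1}:=\begin{cases}
\xi_k^{(i)}/R&\text{if $i$ is the only large index},\\[1mm]
\dfrac{\xi_k^{(i)}\xi_k^{(i+d)}}{R(d+1)}&\text{if $i,i+d$ are the only large indices and $d\ge2$},\\[2mm]
0&\text{otherwise.}
\end{cases}
\]
By \eqref{eq:glue}, this is a bounded minorant at scale $R^{k+1}T$. Let $\phi(x):=\Delta\lfloor\log_+x/\Delta\rfloor$ and
\[
a_k:=\bbE[\xi_k\phi(\xi_k)],\qquad b_k:=\bbE[\xi_k;\,\xi_k\ge R],\qquad q_k:=\bbE[\xi_k(\log_+\xi_k)^2].
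\]

We use three facts. First, any given set of indices contains no large one with probability at least $1-b_k$. Second, for $x,x'\ge R$ and $d<R$,
\[
\phi(x/R)=\phi(x)-\Delta,\qquad \phi\Big(\frac{xx'}{R(d+1)}\Big)\ge\phi(x/R)+\phi(x'/R).
\]
Third, $\sum_{d=2}^{R-1}\frac{R-d}{R(d+1)}$ lies between $\Delta-2$ and $\Delta$. For $b_k\le1$ they give
\begin{gather}
a_{k+1}\ge(1-b_k)(a_k-\Delta b_k)\big(1+2(\Delta-2)b_k\big),\label{eq:ak}\\
\bbE\xi_{k+1}\le b_k(1+\Delta b_k),\qquad q_{k+1}\le q_k(1+4\Delta b_k).\label{eq:bk}
\end{gather}

The function $x\mapsto(1-x)(1-\frac{2\Delta x}{1+\delta})(1+2(\Delta-2)x)$ has derivative at least $2$ at the origin. So it is at least $e^x$ on some interval $[0,\gep_1]$, with $0<\gep_1\le1/2$. By \eqref{eq:ak},
\[
a_k\ge\tfrac{1+\delta}2\ \text{ and }\ b_k\le\gep_1\quad\Longrightarrow\quad a_{k+1}\ge a_ke^{b_k}.
\]
Take $\gep:=\min(\gep_1e^{-3\Delta},\delta/(2\Delta))$, so that $a_0\ge(1+\delta)/2$. Put $s_k:=\sum_{i<k}b_i$. As long as $s_k\le3$, induction gives
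\[
b_k\le\bbE\xi_k\le\gep e^{\Delta s_k}\le\gep_1,\qquad a_k\ge a_0e^{s_k}.
\]
Suppose that $s_k\le2$ for all $k$. Then $b_k\to0$, and $q_k$ is bounded by \eqref{eq:bk}. By Cauchy--Schwarz $a_k^2\le q_kb_k\to0$, a contradiction. Hence there is a first $k$ with $s_k>2$. For this $k$ we have $s_k\le3$, so $a_k\ge e^2/2>3$ and $\bbE\xi_k\le1/2$.

\smallskip
\emph{Step 2: there are a minorant $\xi'$ and $w>0$ with $w\,\bbP(\xi'\ge w)\ge4$.} Let $\xi$ be as in Step 1, bounded by an integer $n$. Define the stopping times
\[
\sigma_0:=0,\qquad \sigma_{l+1}:=\inf\{i\ge\sigma_l+2:\ \xi^{(i)}\ge i-\sigma_l+1\}.
\]
Let $\Pi_j:=\prod_{l=1}^j\xi^{(\sigma_l)}/(\sigma_l-\sigma_{l-1}+1)$ if $\sigma_j<\infty$, and $\Pi_j:=0$ otherwise. A finite $\sigma_j$ is at most $jn$. So $\xi':=\Pi_j/(jn)$ is a minorant by \eqref{eq:glue}.

For every $i$ we have $\bbP(\sigma_1\ge i)\ge1-\bbE\xi\ge1/2$. Therefore
\[
\bbE\Pi_1\ge\frac12\,\bbE\Big[\xi\sum_{3\le i\le\xi}\frac1i\Big]\ge\frac12\,\bbE\big[\xi(\log_+\xi-\log3)\big]>1,
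\]
and $\bbE\Pi_j=(\bbE\Pi_1)^j$ grows exponentially. Since $\Pi_j\in\{0\}\cup[1,n^j]$,
\[
\bbE\Pi_j\le(1+j\log n)\,\sup_{w}w\,\bbP(\Pi_j\ge w).
\]
It now suffices to take $j$ large.

\smallskip
\emph{Step 3: rare stretches.} We conclude as in \cite{BG}. Let $\theta:=\bbP(\xi'\ge w)$. Apply \eqref{eq:glue}, at the scale $T'$ of $\xi'$, to all even-numbered blocks in which the translate of $\xi'$ is at least $w$. The numbers $i_{l+1}-i_l+1$ are IID with mean at most $3/\theta$. By the law of large numbers and Jensen's inequality, almost surely
\[
\liminf_{R\to\infty}\frac1R\log W_{RT'}^\gga\ge\frac\theta2\log\frac{w\theta}3>0 .
\]
Adding an upper excursion at each end shows that $Z(-T',(R+1)T')/W_{RT'}$ is at least an inverse polynomial in $R$. Together with $Z_{N,\go}\ge K(N)/2$ and Fatou's lemma, this gives $\tf>0$. \qed

\section{Proof of Proposition \ref{prop:main}}\label{sec:prop}

We first collect some facts. In both regimes $\gk/\ga\to0$ and, uniformly in $t\ge1$,
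\begin{equation}\label{eq:c0}
\tfrac12K(t/\eta)\sim c_0\,t^{-1-\ga},\qquad c_0:=\begin{cases}\ga\,\eta^{1+\ga}/2&\text{in Regime I},\\ r\eta^2/u_*&\text{in Regime II}.\end{cases}
\end{equation}
Let $\tP_{s,t}$ be the law with density $e^{\gga(U_t-U_s)+D\gga\gk(t-s)}$ with respect to $\bbP$. Under it, $U$ has drift $D(\gga-\gk)$ on $[s,t]$ and is unchanged elsewhere.

Let $X$ be a Brownian motion with variance $2D$ and drift $-D\gga_0$. Put $\cA_t:=\int_0^te^{X_y}\dd y$, and let $\cA'$ be an independent copy of $\cA$. Dufresne's identity \cite{D} states that $1/(D\cA_\infty)$ has the Gamma law of shape $\gga_0$ and scale $1$. Consequently
\begin{equation}\label{eq:Theta}
\Theta_0:=\bbE\big[(\cA_\infty+\cA'_\infty)^{\gga_0-1}\big]
=\frac{D^{1-\gga_0}}{\Gamma(\gga_0)^2}\int_0^\infty\!\!\!\int_0^\infty\frac{e^{-x-y}\dd x\dd y}{(x+y)^{1-\gga_0}}=\lim\Theta .
\end{equation}

In Regime II, averaging over the signs of the short excursions turns the partition function into $u_*e^{U}$. (For $\ga>1$, such an effect is noted in \cite[Rem.~1.5]{BCPSZ}.) We need the following form of this fact, proved in Appendix \ref{app}.

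\begin{lemma}\label{lem:avg}
In Regime II, fix $\ell\ge1$. Write as $u_*e^{U_t-U_s}\zeta(s,t)$ the contribution to $Z(s,t)$ of the paths with no upper excursion longer than $\ell$. Then:
\begin{itemize}
\item[(a)] $\tE_{s,t}|\zeta(s,t)-1|\to0$, uniformly for $1\le t-s\le\gk^{-2}$;
\item[(b)] $\eta\sum_{t:\,x\le t-s\le x+1}\tE_{s,t}\,\zeta(s,t)\le Ce^{\gk^2x}$ for all $x\ge0$.
\end{itemize}
\end{lemma}

\subsection{Localization for $\Phi>1/2$}

Take $T=\exp(\ga^{-3/2})$ in Regime I and $T=\gk^{-2}$ in Regime II, rounded up to $\eta\N$. Then $\gk T\to\infty$ and $\gk\log T\to0$. By \eqref{eq:c0} we can take $c_-\sim c_0$. Fix a large $M$ and set
\begin{gather*}
\cD:=\{(s,t):\ T/M\le s<t\le T-T/M,\ \ 1/M\le\gk(t-s)\le M\},\\
y_{s,t}:=T^{-1-\ga}g(t-s)\,e^{U_t-U_s}.
\end{gather*}

\emph{Step 1: reduction to a Brownian functional.} We construct variables $\chi_{s,t}\in[0,1]$, living on the first block, such that
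\begin{equation}\label{eq:chi}
W_T\ge Y':=\eta^2\sum_{\cD}y_{s,t}\chi_{s,t},\qquad \min_{\cD}\tE_{s,t}\,\chi_{s,t}\to1 .
\end{equation}
In Regime II we take $\chi_{s,t}=(1-o(1))\min(1,\zeta(s,t))$, with $\ell=1$, and use Lemma \ref{lem:avg}(a).

In Regime I, let $\Gamma_+(t)$ be the total weight of the paths that start at $t$, have length at most $\sqrt T$, and have no lower excursion longer than $1$. Define $\Gamma_-(s)$ in the same way with paths ending at $s$. Let $q:=\frac12\bP(\tau_1>1/\eta)\sim\eta^\ga/2$. Keep in $W_T$ the paths with exactly one lower excursion longer than $1$, and require it to lie in $\cD$. Since $c_0^2\sim\ga^2\eta^2q^2$, the inequality in \eqref{eq:chi} holds with
\[
\chi_{s,t}=(1-o(1))\min(1,q\Gamma_-(s))\min(1,q\Gamma_+(t)).
\]
The tilt does not affect $\Gamma_\pm$, so it remains to show that $\bbE\min(1,q\Gamma_+(0))\to1$.

Let $\bP^\circ$ be the law of the terminating renewal with step weights $K(n)$ for $n\le1/\eta$ and $K(n)/2$ for $n>1/\eta$. Its killing probability is $q$. Let $S$ be the union of its steps of rescaled length at most $1$, and let $V(S)$ be the total increment of $V$ on $S$. From $(1+e^x)/2\ge e^{x/2}$ we get
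\[
q\Gamma_+(0)\ge\bE^\circ\big[e^{V(S)/2};\ \text{total length}\le\sqrt T\big].
\]
Now $\bE^\circ|S|=q^{-1}\sum_{n\le1/\eta}\eta nK(n)=O(\ga)$. The mean number of steps longer than $1$ equals $1$, and the mean number of steps longer than $T^{1/4}$ is $O(T^{-\ga/4})=o(1)$. Hence, under $\bP^\circ\otimes\bbP$, the total length is at most $\sqrt T$ with probability tending to one, and $V(S)\to0$ in probability. This proves \eqref{eq:chi}.

\smallskip
\emph{Step 2: the minorant $\xi:=(Y')^\gga$ has small mean.} Let $Y:=\eta^2\sum_\cD y_{s,t}\ge Y'$. Cover $\cD$ by $O(T/\gk)$ unit squares $[i,i+1)\times[j,j+1)$. On each of them, $\eta^2\sum e^{U_t-U_s}$ is $e^{U_j-U_{i+1}}$ times an independent factor of bounded mean. Its moment of order $\gga$ is therefore bounded. On $\cD$ we have $g^\gga=O(\gk^2)$ in both regimes. Thus
\[
\bbE\xi\le\bbE Y^\gga=O(\gk).
\]

\emph{Step 3: the logarithmic moment.} The function $\psi(y):=y^{\gga-1}(\log_+y^\gga+1/\ga)$ is non-increasing, because $1-\gga=\ga\gga$. By Step 2,
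\[
\bbE[\xi\log_+\xi]=\bbE[Y'\psi(Y')]-o(1).
\]
Write $L=t-s$, and let $A=A_{s,t}$ be any variable with $y_{s,t}A\ge Y$. Then $\psi(Y')\ge\psi(y_{s,t}A)$, so
\begin{equation}\label{eq:bias}
\bbE[Y'\psi(Y')]\ge\frac{\eta^2}T\sum_\cD g(L)^\gga e^{-D\gga\gk L}\,\tE_{s,t}\big[\chi_{s,t}A^{\gga-1}\gga\log_+(y_{s,t}A)\big].
\end{equation}

Let $x:=(s+t)/2$. We take $A:=c_g(A_1A_2+A_3)$, where $c_g:=\max_\cD g/\min_\cD g$ and
\begin{gather*}
A_1:=\eta\sum_{s'\le x}e^{U_s-U_{s'}},\qquad A_2:=\eta\sum_{t'\ge x}e^{U_{t'}-U_t},\\
A_3:=\eta^2\sum_{(s',t')\in\cD:\ x\notin[s',t']}e^{U_{t'}-U_{s'}-(U_t-U_s)}.
\end{gather*}
We have $c_g=1$ in Regime II and $c_g\le M^4$ in Regime I, so $c_g^{\gga-1}\to1$ in both.

Consider any sequence of points $(s,t)\in\cD$, and work under $\tP_{s,t}$. The variables $A_1,A_2$ are independent. In $A_1$, the exponent has drift $-D\gga_0+o(1)$ as $s'$ moves away from $s$ in either direction. So $A_1$ converges in law to $\cA_\infty+\cA'_\infty$, and the same holds for $A_2$.

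The following estimates hold in probability. We have $U_t-U_s=D\gga L+o(L)$. The largest rise of $U$ within $[s,x]$, or within $[x,t]$, is $D\gga L/2+o(L)$. On $[0,s]$ and $[t,T]$ the drift is negative and bounded away from zero, so the largest rise there is $O(\log T)=o(L)$. It follows that
\[
A_3\le(T+1)^2e^{-D\gga L/2+o(L)}\to0,\qquad \log(y_{s,t}A)=D\gga L+o(L).
\]

By Fatou's lemma, \eqref{eq:Theta} and \eqref{eq:chi}, the expectation in \eqref{eq:bias} is at least $(1-o(1))D\gga^2\Theta^2L$, uniformly on $\cD$. Therefore
\[
\bbE[\xi\log_+\xi]\ge\Big(1-\frac2M\Big)D\gga^2\Theta^2\int_{1/(M\gk)}^{M/\gk}L\,g(L)^\gga e^{-D\gga\gk L}\dd L-o(1).
\]
The limit of the right-hand side tends to $\Phi>1/2$ as $M\to\infty$. For $M$ large, Lemma \ref{lem:loc} thus gives $\tf>0$ eventually.

\subsection{Delocalization for $\Phi<1/2$ in Regime I}

Take $T=1$. Call an excursion \emph{long} if it jumps over $d\ge1$ whole blocks. The long excursions cut a path into \emph{links}. A link visits every block of some interval $I$, and may consist of a single point.

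Let $k(d):=d^{-1-\ga}$. By \eqref{eq:c0}, the factor $K/2$ of a long excursion is at most $\eta^{1+\ga}k_0(d)$, where
\[
k_0:=\ga'k,\qquad \ga'\sim\ga/2,\qquad \|k_0\|_1\to1/2 .
\]
If the excursion is lower and jumps over the interval $J$, we keep with it the factor $e^{V(J)}$, where $V(J)$ is the increment of $V$ over those blocks. We assign the remaining increments to the two adjacent links, and we give each link a factor $\eta^{1+\ga}$.

For given signs of the adjacent long excursions, let $\Lambda(I)$ be the resulting total weight of all links on $I$. It lives on $I$.

\smallskip
\emph{Links.} Since $1-m\le\ga$, we have $\bbE\Lambda(I)\le w(|I|)$, where
\[
w(L):=e^{\ga L}\eta^{1+\ga}\sum_{s\in B_1,\,t\in B_L}\bP\big(s+\eta\tau\text{ contains $t$ and meets each of }B_1,\dots,B_L\big).
\]
By \eqref{eq:sibuya}, $\eta^\ga\sum_{l\le1/\eta}u(l)\to1$. Hence $w(1)\le1+o(1)$. Similarly,
\[
w(2)\sim\int_0^1\!\!\int_1^2\frac{(t-s)^{\ga-1}}{\Gamma(\ga)}\dd t\dd s=O(\ga).
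\]
Next, the renewal meets a given block at distance at least $1$ with probability at most $2\ga$. Indeed, the mean number of its points in that block and the following one is at most $2u(1/\eta)/\eta$. Conditionally on meeting the block, this mean is at least $u(1/\eta)/(\ga\eta)$ by \eqref{eq:sibuya}.

Applying this bound to $B_3,B_5,\dots$ gives $w(L)\le2e^{\ga L}(2\ga)^{\lfloor(L-1)/2\rfloor}$. So $w(L)\le(C\ga)^{L/4}$ for all $L\ge2$, and
\begin{equation}\label{eq:w}
\sum_LL^2\max\big(w(L),w(L)^\gga\big)\le1+o(1).
\end{equation}

\emph{Gaps.} Consider the alternating sequences of long upper excursions and links which fill an interval $J$, beginning and ending with an excursion. Their total weight $G_1(J)$ lives on $J$. Its mean is at most $f(|J|)$, where
\[
f=k_0+k_0*w*f .
\]
Summing the geometric series gives $\|f\|_1\le1+o(1)$.

For $n=d-L$ and $1\le i\le n/2$ we have $k(n-i)\le k(d)(1+16L^2i/n)$. Moreover $\sum_{i\le n/2}ik(i)\le n/2$. Fix $d_0$ and let $\beta:=\max_{d\le d_0}f(d)/k(d)$. Splitting the convolution at $n/2$, we get for $d\le d_0$
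\[
(k_0*f)(d-L)\le k(d)\big[\ga'\|f\|_1+\beta\|k_0\|_1+16L^2\ga'\beta\big].
\]
With \eqref{eq:w}, this yields $\beta\le(2+o(1))\ga'+(\frac12+o(1))\beta$, uniformly in $d_0$. Hence $f\le\beta_0k$ for some $\beta_0\sim2\ga$. We set $G_0:=G_1/\beta_0$.

\smallskip
\emph{Clusters.} A cluster $c$ is a sequence of adjacent intervals $I_0,J_1,I_1,\dots,J_j,I_j$ with $j\ge1$. The $I_i$ carry links and the $J_i$ carry long lower excursions. Its weight is
\[
W(c):=\beta_0\prod_{i=0}^j\Lambda(I_i)\prod_{i=1}^jk_0(|J_i|)\,e^{V(J_i)} .
\]
Add the lower excursions $(-2,0)$ and $(N,N+2)$ to a path from $0$ to $N$. The new path decomposes into clusters and gaps, so $\bbE\log Z(0,N)\le\bbE\log S_{N+5}+C$, with $C$ independent of $N$. It remains to estimate $a$ and $b$.

Put
\[
e(d):=k_0(d)^\gga\,\bbE e^{\gga V_d}=(1+o(1))\frac\ga{2d}e^{-\gga\gk d}.
\]
By independence and Jensen's inequality,
\[
\bbE W(c)^\gga\le\beta_0^\gga\prod w(|I_i|)^\gga\prod e(|J_i|),\qquad\text{with }\beta_0^\gga\sim2\ga .
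\]
Since $\gk\sim\ga^2/\Phi$, we have $\sum_de(d)\log(d+2)=O(\ga\log^2\ga)$. The function $\log(\cdot+2)$ is subadditive. Using \eqref{eq:w} and summing over $j$, we find $b=O(\ga\log^2\ga)\to0$.

For $a$, we use
\[
\log_+W(c)^\gga\le\sum_i\log_+\Lambda(I_i)^\gga+\sum_iV(J_i)_+
\]
and the elementary inequality
\begin{equation}\label{eq:elem}
y^\gga\log_+y^\gga\le y/\ga .
\end{equation}
By \eqref{eq:elem} and \eqref{eq:w}, the first sum contributes $O(\ga\log^2\ga)$ to $a$. For the second, we have $\tE_{0,d}(V_d)_+\le d+\sqrt{2d}$ and
\[
\sum_de(d)(d+\sqrt{2d})\sim\frac\ga{2\gk}.
\]
As $\sum_de(d)\to0$, the clusters with $j\ge2$ only change the bound by a factor $1+o(1)$. So $a\le(1+o(1))\ga^2/\gk+o(1)\to\Phi<1/2$, and Lemma \ref{lem:deloc} gives $\tf=0$ eventually.

\subsection{Delocalization for $\Phi<1/2$ in Regime II}

Let $\Theta_T:=T^{-1}\bbE\cA_T^{\gga_0}$. Write $\cA_T^{\gga_0}=\int_0^Te^{X_t}\cA_T^{\gga_0-1}\dd t$ and tilt by the mean-one variable $e^{\gga_0X_t}$, which reverses the drift of $X$ on $[0,t]$. This gives
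\[
\Theta_T=\frac1T\int_0^T\bbE\big[(\cA_t+\cA'_{T-t})^{\gga_0-1}\big]\dd t .
\]
For $T\ge2$ the integrand is at most $\bbE\cA_1^{\gga_0-1}<\infty$. So $\Theta_T\to\Theta_0$ as $T\to\infty$. Fix $T\ge2$ such that $(\Theta_T/\Theta_0)^2\Phi<1/2$. We use blocks of length $T$, rounded up to $\eta\N$. Constants may depend on $T$.

Cut a path at those upper excursions which jump over at least one whole block. The pieces have no upper excursion longer than $2T$, so we can apply Lemma \ref{lem:avg} with a fixed $\ell>2T$. We take one cluster for each interval, and $G_0(J):=|J|^{-1-\ga}$. With $L:=nT$, the cluster on $\{1,\dots,n\}$ has weight
\begin{gather*}
W:=r'\,T^{-1-\ga}e^{U_L}\,\Xi,\\
\Xi:=\eta^2\sum_{s\in B_1,\ t\in B_n,\ s\le t}e^{-U_s}\,\zeta(s,t)\,e^{-(U_L-U_t)}.
\end{gather*}
By \eqref{eq:c0}, there is $r'\sim r$ such that $Z(0,NT)$ is at most a constant times a translate of $S_{N+1}$.

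Write $\tE=\tE_{0,L}$. The three factors in each term of $\Xi$ are independent. Lemma \ref{lem:avg}(b) gives $\tE\Xi\le Ce^{\gk^2L}$. For $3T\le L\le\gk^{-2}$, Lemma \ref{lem:avg}(a) lets us replace $\zeta$ by $1$, with an error in $L^1$ that tends to zero uniformly. Then $\Xi$ becomes a product of two independent Riemann sums, each converging to a copy of $\cA_T$. Uniformly in this range,
\[
\tE\,\Xi^\gga\to(T\Theta_T)^2 .
\]

Now
\[
\log_+W^\gga\le D\gga^2L+|U_L-\tE U_L|+\log_+\Xi^\gga .
\]
We bound the contribution of the second term by H\"older's inequality and that of the third by \eqref{eq:elem}:
\[
\bbE[W^\gga\log_+W^\gga]\le\frac{(r')^\gga}Te^{-D\gga\gk L}\Big(D\gga^2L\,\tE\,\Xi^\gga+C\sqrt L\,e^{\gk^2L}\Big).
\]
Sum over $L\in T\N$, recalling that $r^\gga$ is of order $\gk^2$. The term with $\sqrt L$ contributes $O(\sqrt\gk)$, and the ranges $L<3T$ and $L>\gk^{-2}$ contribute $o(1)$. Comparing with \eqref{eq:Phi},
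\[
\limsup a\le(\Theta_T/\Theta_0)^2\,\Phi<1/2 .
\]
Finally, $\bbE W^\gga\le C\gk^2e^{-D\gga\gk L/2}$, so $b=O(\gk\log(1/\gk))\to0$. Lemma \ref{lem:deloc} gives $\tf=0$ eventually. This completes the proof of Proposition \ref{prop:main}. \qed

\appendix

\section{Proof of Lemma \ref{lem:avg}}\label{app}

Let $\bar u(n):=\sup_{i\ge n}u(i)$. From \eqref{eq:sibuya} and the renewal asymptotics recalled before \eqref{eq:r}, we have throughout Regime II
\begin{equation}\label{eq:ubar}
\sum_{l=0}^n\bar u(l)\le C(n+1)\bar u(n),\qquad \bar u(\lceil n/3\rceil)\le C\bar u(n).
\end{equation}
Moreover, $u(n)\sim\bar u(n)\sim u_*$ uniformly for $1\le\eta n\le\gk^{-2}$. For $\ga\nearrow1$ this uses $\gk^{1-\ga}\to1$, and for $\ga=1$ it uses $\log\gk=o(\log\eta)$.

Let $Q$ be the sum of $\min(x,1)^2$ over the rescaled lengths $x$ of the excursions up to $n$, and put $u^+(n):=\bE[e^{\ell^2Q};\,n\in\tau]$. We first show that, uniformly in $n$,
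\begin{equation}\label{eq:uplus}
u^+(n)\le u(n)+o(1)\,e^{\gk^2\eta n}\,\bar u(n).
\end{equation}
Define
\[
\nu(n):=K(n)\big(e^{\ell^2\min(\eta n,1)^2}-1\big),\qquad \hat u(n):=e^{-\gk^2\eta n}\bar u(n).
\]
Then $u^+=\sum_{j\ge0}(u*\nu)^{*j}*u$. The $j$-th term, multiplied by $e^{-\gk^2\eta n}$, is at most $(\hat u*\nu)^{*j}*\bar u$. So it suffices to prove that $\hat u*\nu*\bar u\le o(1)\,\bar u$.

Put
\[
\|\nu\|:=\sum_n\nu(n)+\sup_nn\nu(n),\qquad E:=\sum_le^{-\gk^2\eta l/3}\bar u(l)\le\frac{Cu_*}{\gk^2\eta}.
\]
In the sum $\sum_{i+j+l=n}\hat u(i)\nu(j)\bar u(l)$, one of the indices is at least $n/3$.
\begin{itemize}
\item If it is $l$, use $\bar u(l)\le C\bar u(n)$.
\item If it is $i$, use $\hat u(i)\le C\bar u(n)e^{-\gk^2\eta l/3}$.
\item If it is $j$, use $\nu(j)\le3\|\nu\|/n$ and sum over $l$ with \eqref{eq:ubar}.
\end{itemize}
Each case contributes at most $CE\|\nu\|\bar u(n)$.

For $\ga<2$ we have $\|\nu\|=O(\CK\eta^\ga)$, so $E\|\nu\|=O(r/\gk^2)=O(r^{1-\gga})$. For $\ga\ge2$ we have $\|\nu\|=O(\eta^2\log(1/\eta))$, while $\gk^2$ is of order $\eta^{(\ga-1)/(\ga+1)}$. In both cases $E\|\nu\|\to0$, which proves \eqref{eq:uplus}.

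\smallskip
Now let $n=(t-s)/\eta$ and $\tE=\tE_{s,t}$. Under the tilted law, $V$ has drift $v:=(\gga-\gk-1)/2\in[-1,0]$ on $[s,t]$. Let $\sigma$ equal $+1$ on the lower excursions of a path and $-1$ on the upper ones. In $u_*\zeta(s,t)$, the path carries the disorder factor
\[
\exp\Big(\frac12\int_s^t\sigma\dd V-\frac{t-s}4\Big),
\]
whose mean is $\exp(\frac v2\int_s^t\sigma)$.

Average over the signs. An excursion of length $x\le\ell$ gives $\cosh(vx/2)\in[1,e^{x^2/8}]$. A longer one must be lower, and gives $e^{vx/2}/2\le1$. Hence
\begin{equation}\label{eq:first}
u_*\tE\zeta\le u^+(n).
\end{equation}
Together with \eqref{eq:ubar} and \eqref{eq:uplus}, this proves (b).

Let $\zeta_1\le\zeta$ be the contribution of the paths whose excursions all have length at most $1$. On every other path $e^{\ell^2Q}-1\ge1$, so
\[
u_*\tE\zeta_1\ge u(n)-\big(u^+(n)-u(n)\big).
\]
For two paths counted in $\zeta_1$, the product of the disorder factors has mean $\exp(\frac12\int_s^t(v\sigma+v\sigma'+\sigma\sigma'))$. Averaging first over the signs $\sigma$ and then over $\sigma'$ gives at most $e^{Q/2+Q'/8}$. Therefore
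\[
u_*^2\,\tE\zeta_1^2\le u^+(n)^2 .
\]
For $1\le t-s\le\gk^{-2}$, both $u(n)$ and $u^+(n)$ equal $(1+o(1))u_*$. So $\zeta_1\to1$ in $L^2$, and $\tE(\zeta-\zeta_1)\to0$ by \eqref{eq:first}. This proves (a). \qed

\begin{thebibliography}{99}

\bibitem{BCPSZ} Q. Berger, F. Caravenna, J. Poisat, R. Sun and N. Zygouras, \emph{The critical curves of the random pinning and copolymer models at weak coupling}, Commun. Math. Phys. \textbf{326} (2014), 507--530.

\bibitem{BG} T. Bodineau and G. Giacomin, \emph{On the localization transition of random copolymers near selective interfaces}, J. Statist. Phys. \textbf{117} (2004), 801--818.

\bibitem{BGLT} T. Bodineau, G. Giacomin, H. Lacoin and F. L. Toninelli, \emph{Copolymers at selective interfaces: new bounds on the phase diagram}, J. Statist. Phys. \textbf{132} (2008), 603--626.

\bibitem{BdH} E. Bolthausen and F. den Hollander, \emph{Localization transition for a polymer near an interface}, Ann. Probab. \textbf{25} (1997), 1334--1366.

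\bibitem{BdHO} E. Bolthausen, F. den Hollander and A. A. Opoku, \emph{A copolymer near a selective interface: variational characterization of the free energy}, Ann. Probab. \textbf{43} (2015), 875--933. We refer to the version arXiv:1110.1315.

\bibitem{CG} F. Caravenna and G. Giacomin, \emph{The weak coupling limit of disordered copolymer models}, Ann. Probab. \textbf{38} (2010), 2322--2378.

\bibitem{CGG} F. Caravenna, G. Giacomin and M. Gubinelli, \emph{A numerical approach to copolymers at selective interfaces}, J. Statist. Phys. \textbf{122} (2006), 799--832.

\bibitem{CEGM} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, \emph{Study of the iterations of a mapping associated to a spin glass model}, Commun. Math. Phys. \textbf{94} (1984), 353--370.

\bibitem{DGLT} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli, \emph{Fractional moment bounds and disorder relevance for pinning models}, Commun. Math. Phys. \textbf{287} (2009), 867--887.

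\bibitem{DR} B. Derrida and M. Retaux, \emph{The depinning transition in presence of disorder: a toy model}, J. Statist. Phys. \textbf{156} (2014), 268--290.

\bibitem{D} D. Dufresne, \emph{The distribution of a perpetuity, with applications to risk theory and pension funding}, Scand. Actuar. J. (1990), 39--79.

\bibitem{GHLO} T. Garel, D. A. Huse, S. Leibler and H. Orland, \emph{Localization transition of random chains at interfaces}, Europhys. Lett. \textbf{8} (1989), 9--13.

\bibitem{G} G. Giacomin, \emph{Random Polymer Models}, Imperial College Press, London, 2007.

\bibitem{M} C. Monthus, \emph{On the localization of random heteropolymers at the interface between two selective solvents}, Eur. Phys. J. B \textbf{13} (2000), 111--130.

\bibitem{TC} L.-H. Tang and H. Chat\'e, \emph{Rare-event induced binding transition of heteropolymers}, Phys. Rev. Lett. \textbf{86} (2001), 830--833.

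\bibitem{T} F. L. Toninelli, \emph{Coarse graining, fractional moments and the critical slope of random copolymers}, Electron. J. Probab. \textbf{14} (2009), 531--547.

\end{thebibliography}

\end{document}
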